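\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb,amsmath,lmodern,hyperref}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemme}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}

\def\R{{\mathbb{R}}}
\def\E{{\mathbb{E}}}
\def\P{{\mathbb{P}}}
\def\Z{{\mathcal{Z}}}
\def\ve{{\varepsilon}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Weak and strong moments]{Weak and strong moments of log-concave measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Lata{\l}a and Wojtaszczyk on the comparison of weak and strong moments: for any log-concave random vector and any norm, the $p$-th moment of the norm is of the same order as its mean plus the largest $p$-th moment of a linear form of norm one. This follows from a new infimum convolution inequality for convex functions, whose cost is the Cram\'er transform. For arbitrary sets, we obtain the optimal concentration up to a factor logarithmic in the dimension.
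\end{abstract}

\maketitle

\section{Introduction}
\label{sect:intro}

These notes ask how far the deviations of a log-concave measure are governed by linear functions. Given a log-concave random vector $X$ in $\R^d$, a norm $\Vert\cdot\Vert$ with dual norm $\Vert\cdot\Vert_*$ and $p\geq 1$, the weak moment of order $p$ is
$$
\sigma_p := \sup_{\Vert t\Vert_*\leq 1} \left(\E\, |t\cdot X|^p\right)^{1/p}.
$$
The strong moment $(\E\Vert X\Vert^p)^{1/p}$ clearly dominates both $\sigma_p$ and $\E\Vert X\Vert$. A conjecture going back to Lata{\l}a and Wojtaszczyk \cite{lw}, and stated in this form in \cite{latala}, predicts the converse:
\begin{equation}
\label{eq:conj}
\left(\E\Vert X\Vert^p\right)^{1/p} \leq C\left(\E\Vert X\Vert + \sigma_p\right),
\end{equation}
with $C$ independent of the dimension, the law, the norm and $p$. Our main result is a proof of \eqref{eq:conj}.

The idea is the following. Write the norm as a maximum of linear forms, and measure how well a random linear form can be correlated with a random point when their mutual information is prescribed. We compare this quantity for the law $\mu$ of $X$ and for a perturbation of $\mu$. To do so we interpolate between two points, one drawn from each measure, and then draw a new linear form from its conditional law given the interpolated point. By log-concavity the interpolated point carries little information, and by linearity the resampling loses no correlation. The inequalities obtained at the different levels of information telescope, which is why the dimension never appears.

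The classical route to concentration goes through the spectral gap. The gap can be estimated by the Brascamp-Lieb inequality, or by the generalizations that Arnaudon, Bonnefont and Joulin \cite{abj} derived from intertwinings between weighted gradients and semigroups. For log-concave measures its order is now known: by the recent solution of the Kannan-Lov\'asz-Simonovits (KLS) conjecture \cite{sz,bkl}, it is attained on linear functions up to a universal factor. However a spectral gap only gives \eqref{eq:conj} with $p\,\sigma_2$ in place of $\sigma_p$. More generally, Poincar\'e and log-Sobolev inequalities measure deviations with one fixed ellipsoid, whereas the body that describes $\sigma_p$ changes shape with $p$. Here the convexity of the potential is used in an integrated form, namely the displacement convexity of entropy, rather than through intertwinings.

The paper is organized as follows. Section \ref{sect:resampling} contains the comparison principle on which the proof rests, Theorem \ref{theo:profile}. In Section \ref{sect:moments} we turn it into an infimum convolution inequality for convex functions and deduce \eqref{eq:conj}, with a constant in front of $\E\Vert X\Vert$ as close to $1$ as desired. These two sections only use classical facts. Section \ref{sect:sets} deals with arbitrary sets, for which Lata{\l}a and Wojtaszczyk also conjectured an optimal concentration inequality. We do not settle this stronger question, but we reduce the loss from a power of $d$ to $\log d$, relying on some recent results that are stated there. The last section gives examples, including non-convex potentials.

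\section{Interpolation and resampling}
\label{sect:resampling}

Unless otherwise stated, $\mu$ is a centered probability measure on $\R^d$ with density $e^{-V}$, where $V:\R^d\to\R\cup\{+\infty\}$ is convex. The letters $c,C,C_0,C_1$ stand for positive universal constants; $c$ and $C$ may change from line to line. The logarithmic Laplace transform of $\mu$ and its Cram\'er transform are
$$
\Lambda(t) := \log\int e^{t\cdot x}\,d\mu(x), \qquad \Lambda^*(x) := \sup_{t\in\R^d}\,\{t\cdot x-\Lambda(t)\}.
$$
The relative entropy $H(\nu|\mu):=\int\log(d\nu/d\mu)\,d\nu$ satisfies
\begin{equation}
\label{eq:entropy}
\int t\cdot x\,d\nu(x)\leq H(\nu|\mu)+\Lambda(t),\qquad t\in\R^d .
\end{equation}
Log-concavity enters through McCann's theorem \cite{mccann}, see also \cite[Theorem 5.15]{villani}. Let $\nu_0,\nu_1$ have bounded densities with respect to $\mu$, and let $(X_0,X_1)$ be an optimal coupling of them for the Wasserstein distance $W_2$. Then the law $\nu_\ve$ of $(1-\ve)X_0+\ve X_1$ satisfies
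\begin{equation}
\label{eq:mccann}
H(\nu_\ve|\mu)\leq(1-\ve)\,H(\nu_0|\mu)+\ve\,H(\nu_1|\mu),\qquad \ve\in[0,1].
\end{equation}

Fix vectors $t_1,\ldots,t_N\in\R^d$ and a probability vector $\pi$ on $\{1,\ldots,N\}$ with positive entries. Let $J$ have law $\pi$, and let $Y$ be a random vector with law $\nu$ and conditional law $\nu_j$ given $J=j$. Their mutual information $I(J;Y):=\sum_j\pi_jH(\nu_j|\nu)$ is at most $\log N$, and
\begin{equation}
\label{eq:chain}
\sum_j\pi_j\,H(\nu_j|\mu)=I(J;Y)+H(\nu|\mu).
\end{equation}
For $\nu$ with a finite first moment, define the correlation profile
$$
\Psi_\nu(r):=\sup\left\{\E\,[t_J\cdot Y] \ :\ J\sim\pi,\ Y\sim\nu,\ I(J;Y)\leq r\right\},\qquad r\geq0 .
$$
It is finite and non-decreasing, and it is constant for $r\geq\log N$, with a value that we denote $\Psi_\nu(\infty)$. Since $\mu$ is centered, $\Psi_\mu\geq\Psi_\mu(0)=0$.

Transport problems under an information constraint were studied in \cite{bwo}. The use of mutual information to bound suprema of Gaussian processes from below in \cite{liu,zadik} was a source of inspiration for what follows. The resampling in the next lemma is the Nishimori identity of Bayesian inference, which was put to a related use in \cite{mnsz}. The lemma does not require log-concavity.

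\begin{lemme}
\label{lem:resampling}
Let $J\sim\pi$, $X\sim\mu$ and $Y\sim\nu$ be defined on the same probability space. Let $\ve\in(0,1)$ and $Z:=(1-\ve)X+\ve Y$. If $I(J;Z)\leq i$, then
$$
(1-\ve)\,\E\,[t_J\cdot X]+\ve\,\E\,[t_J\cdot Y]\leq(1-\ve)\,\Psi_\mu(i)+\ve\,\Psi_\nu(i).
$$
\end{lemme}

\begin{proof}
Given $(J,X,Y)$, draw $J'$ according to the conditional law of $J$ given $Z$. Then $(J',Z)$ has the same law as $(J,Z)$. In particular $J'\sim\pi$, and the left-hand side equals
$$
\E\,[t_J\cdot Z]=\E\,[t_{J'}\cdot Z]=(1-\ve)\,\E\,[t_{J'}\cdot X]+\ve\,\E\,[t_{J'}\cdot Y].
$$
Moreover $J'$ is conditionally independent of $(X,Y)$ given $Z$. By the data processing inequality, both $I(J';X)$ and $I(J';Y)$ are at most $I(J';Z)=I(J;Z)\leq i$. Hence the last two expectations are bounded by $\Psi_\mu(i)$ and $\Psi_\nu(i)$ respectively.
\end{proof}

We can now show that a perturbation of $\mu$ creates essentially no correlation at levels of information above its own entropy.

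\begin{theo}
\label{theo:profile}
Let $\nu$ have a bounded density with respect to $\mu$, and let $h\geq H(\nu|\mu)$. Then for every $b>0$,
$$
\Psi_\nu(\infty)\leq\Psi_\nu(b)+\left(1+\frac hb\right)\Psi_\mu(\infty).
$$
\end{theo}

\begin{proof}
Let $\ve\in(0,1)$ be so small that $\eta:=\ve(b+h)<b$, and fix $u\geq0$. Take any coupling $(J,X)$ of $\pi$ and $\mu$ with $I(J;X)\leq u$, and any coupling $(J,Y)$ of $\pi$ and $\nu$ with $I(J;Y)\leq u+b$. The conditional laws $\mu_j\leq\mu/\pi_j$ and $\nu_j\leq\nu/\pi_j$ have bounded densities with respect to $\mu$. We glue the two couplings by requiring that, given $J=j$, the pair $(X,Y)$ be an optimal coupling of $\mu_j$ and $\nu_j$.

Let $m_j$ be the conditional law of $Z=(1-\ve)X+\ve Y$ given $J=j$. By \eqref{eq:chain} and \eqref{eq:mccann},
\begin{align*}
I(J;Z)\leq\sum_j\pi_jH(m_j|\mu)&\leq(1-\ve)\sum_j\pi_jH(\mu_j|\mu)+\ve\sum_j\pi_jH(\nu_j|\mu)\\
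&\leq(1-\ve)\,u+\ve\,(u+b+h)=u+\eta .
\end{align*}
Applying Lemma \ref{lem:resampling} and taking the supremum over the two initial couplings, we get
\begin{equation}
\label{eq:increments}
\ve\left[\Psi_\nu(u+b)-\Psi_\nu(u+\eta)\right]\leq(1-\ve)\left[\Psi_\mu(u+\eta)-\Psi_\mu(u)\right].
\end{equation}
If $\Psi$ is non-decreasing and eventually constant, and $0\leq\alpha\leq\beta$, then
$$
\int_0^\infty\left[\Psi(u+\beta)-\Psi(u+\alpha)\right]du=\int_\alpha^\beta\left[\Psi(\infty)-\Psi(u)\right]du .
$$
Integrating \eqref{eq:increments} over $u\in[0,\infty)$ therefore gives
$$
\ve\,(b-\eta)\left[\Psi_\nu(\infty)-\Psi_\nu(b)\right]\leq(1-\ve)\,\eta\,\Psi_\mu(\infty).
$$
It remains to divide by $\ve$ and let $\ve\to0$.
\end{proof}

\section{Infimum convolution and comparison of moments}
\label{sect:moments}

Infimum convolution inequalities were introduced by Maurey \cite{maurey}. Bobkov and Ledoux \cite{bl} showed that the Brascamp-Lieb inequality is the linearization of such an inequality, whose cost is built from the potential $V$. This cost degenerates where $V$ is flat. Lata{\l}a and Wojtaszczyk \cite{lw} observed that, for symmetric measures, the largest convex cost depending on $x-y$ that one can hope for is essentially the Cram\'er transform. They conjectured that it is admissible, up to a universal rescaling, for all symmetric log-concave measures. They proved this for product measures and $\ell_r$ balls, and the version for convex functions was studied for product measures in \cite{sst}.

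Theorem \ref{theo:profile} yields an inequality with this cost for every log-concave measure, provided the test function is convex and a dilation is allowed. For $\theta\in(0,1)$ and a convex function $f:\R^d\to\R$, set
$$
Q_\theta f(x):=\inf_{y\in\R^d}\left\{f(y)+\theta\,\Lambda^*(x-y)\right\}.
$$

\begin{theo}
\label{theo:ic}
For every convex function $f:\R^d\to\R$ and every $\theta\in(0,1)$,
\begin{equation}
\label{eq:ic}
\log\int e^{Q_\theta f}\,d\mu\leq\int f\left(\frac{x}{1-\theta}\right)d\mu(x).
\end{equation}
\end{theo}

\begin{proof}
Denote by $R$ the right-hand side, which we may assume finite. The function $Q_\theta f$ is convex and bounded above by $f$. So it is either identically $-\infty$, in which case there is nothing to prove, or finite everywhere. In the latter case it equals its biconjugate:
\begin{equation}
\label{eq:dual}
Q_\theta f(x)=\sup_{t\in\R^d}\left\{t\cdot x-f^*(t)-\theta\,\Lambda(t/\theta)\right\},
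\end{equation}
where $f^*$ is the Legendre transform of $f$. The supremum may be restricted to a countable set of vectors $t$. By monotone convergence, it is thus enough to prove \eqref{eq:ic} with $Q_\theta f$ replaced by
$$
g(x):=\max_{j\leq N}\left\{t_j\cdot x-f^*(t_j)-\theta\,\Lambda(t_j/\theta)\right\},
$$
where all the numbers $f^*(t_j)$ and $\Lambda(t_j/\theta)$ are finite.

Let $\nu$ have a bounded density with respect to $\mu$, and let $h>H(\nu|\mu)$. Take $Y\sim\nu$, let $J$ be the first index that achieves the maximum in $g(Y)$, and let $\pi$ be the law of $J$. We discard the indices of probability zero. Then
$$
\int g\,d\nu\leq\Psi_\nu(\infty)-\sum_j\pi_jf^*(t_j)-\theta\sum_j\pi_j\Lambda(t_j/\theta).
$$
Choose $b:=h(1-\theta)/\theta$, so that $1+h/b=1/(1-\theta)$ and $\theta(b+h)=h$. By \eqref{eq:entropy} applied to the vectors $t_j/\theta$, together with \eqref{eq:chain},
$$
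\Psi_\nu(b)\leq h+\theta\sum_j\pi_j\Lambda(t_j/\theta).
$$
By Young's inequality $t\cdot y\leq f^*(t)+f(y)$ applied with $y=x/(1-\theta)$,
$$
\frac{\Psi_\mu(\infty)}{1-\theta}\leq\sum_j\pi_jf^*(t_j)+R .
$$
Theorem \ref{theo:profile} and the last three displays give $\int g\,d\nu\leq h+R$. Hence
$$
\int g\,d\nu-H(\nu|\mu)\leq R .
$$
If $\nu$ has density proportional to $e^{\min(g,M)}$ with respect to $\mu$, the left-hand side is at least $\log\int e^{\min(g,M)}\,d\mu$. We conclude by letting $M\to\infty$.
\end{proof}

Let us turn to the comparison \eqref{eq:conj}. For the Euclidean norm it is Paouris' inequality \cite{paouris}, in the form given in \cite{allopt}. For $\ell_r$ norms with $r\geq2$, it was proved by Lata{\l}a and Strzelecka \cite{ls} with a constant proportional to $r$. For a general norm, Lata{\l}a and Nayar \cite{ln} bounded the strong moment by $C\sqrt{(d+p)/p}\;\sigma_p$, and the KLS theorem bounds it by $\E\Vert X\Vert+Cp\,\sigma_2$. Combining the two proves \eqref{eq:conj} with a constant of order $d^{1/3}$.

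We need one classical fact, for which we refer to \cite{bgvv}. A log-concave real random variable $\xi$ satisfies $\Vert\xi\Vert_q\leq C(q/p)\Vert\xi\Vert_p$ for $q\geq p\geq1$. Consequently, if $\Vert\xi\Vert_p\leq1$ and $C_1$ is large enough,
$$
\E\,e^{p|\xi|/C_1}\leq\sum_{k\leq p}\frac{(p/C_1)^k}{k!}+\sum_{k>p}\frac{(Ck/C_1)^k}{k!}\leq e^p .
$$
In other words, for $X\sim\mu$ and $p\geq1$,
\begin{equation}
\label{eq:laplace}
\Lambda(p\,t/C_1)\leq p\qquad\mbox{whenever}\qquad\Vert t\cdot X\Vert_p\leq1 .
\end{equation}

\begin{theo}
\label{theo:moments}
There is a universal constant $C$ such that for every log-concave random vector $X$ in $\R^d$, every norm, every $p\geq1$ and every $\delta\in(0,1]$,
$$
\left(\E\Vert X\Vert^p\right)^{1/p}\leq(1+\delta)\,\E\Vert X\Vert+\frac C\delta\,\sigma_p .
$$
\end{theo}

\begin{proof}
Assume first that $X$ is centered and not identically zero. Restricting to the span of its support, we may suppose that its law $\mu$ has a density. Set
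$$
\theta:=\frac{\delta}{1+\delta},\qquad\kappa:=\frac{\theta p}{C_1\sigma_p},\qquad f:=\kappa\,\Vert\cdot\Vert .
$$
If $\Vert t\Vert_*\leq\kappa$, then $f^*(t)=0$, and $\Lambda(t/\theta)\leq p$ by \eqref{eq:laplace}. Young's inequality for $f$ and for $\Lambda^*$ then gives $Q_\theta f(x)\geq\kappa\Vert x\Vert-\theta p$. Thus Theorem \ref{theo:ic} yields
\begin{equation}
\label{eq:exp}
\E\exp\Big(\kappa\big(\Vert X\Vert-(1+\delta)\,\E\Vert X\Vert\big)\Big)\leq e^{\theta p}.
\end{equation}
Since $y_+^p\leq(p/(e\kappa))^p\,e^{\kappa y}$ for all $y\in\R$, the positive part of $\Vert X\Vert-(1+\delta)\E\Vert X\Vert$ has $L^p$ norm at most
$$
\frac{p}{\kappa}\,e^{\theta-1}\leq\frac{C_1\sigma_p}{\theta}\leq\frac{2C_1}{\delta}\,\sigma_p .
$$

In general we apply this to $X-\E X$. Since $\Vert\E X\Vert\leq\sigma_p$, centering changes the mean of the norm, the strong moment and the weak moment by at most $\sigma_p$ each.
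\end{proof}

In terms of tails, the theorem says that above its mean a norm deviates no more than a single linear form does.

\begin{cor}
\label{cor:tails}
For every log-concave random vector $X$, every norm and every $s>0$ with $s\geq\E\Vert X\Vert$,
$$
\P\left(\Vert X\Vert>Cs\right)\leq\sup_{\Vert t\Vert_*\leq1}\P\left(|t\cdot X|>s\right).
$$
\end{cor}

\begin{proof}
If the supremum is larger than $1/e$, Markov's inequality suffices. Otherwise let $p\geq1$ be any number such that the supremum is at most $e^{-p}$. Borell's lemma \cite{bgvv} gives $\P(|t\cdot X|>us)\leq e^{-pu/4}$ for $u\geq1$ and $\Vert t\Vert_*\leq1$, hence $\sigma_p\leq Cs$. By Theorem \ref{theo:moments} the strong moment of order $p$ is at most $Cs$. Markov's inequality then bounds $\P(\Vert X\Vert>eCs)$ by $e^{-p}$.
\end{proof}

The constant $1$ in front of $\E\Vert X\Vert$ is also conjectured in \cite{lw,latala}, and the argument above does not reach it. We obtain it in the next section at the price of a logarithm.

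\section{Concentration for arbitrary sets}
\label{sect:sets}

Let $X\sim\mu$ and $p\geq1$. The $L^p$ centroid body $\Z_p$ is the symmetric convex body with support function $t\mapsto\Vert t\cdot X\Vert_p$. Testing on half-spaces shows that, for symmetric $\mu$ and large $p$, no convex body essentially smaller than $\Z_p$ can enlarge all sets of measure $1/2$ to sets of measure $1-e^{-p}$. The conjecture of \cite{lw} implies that a universal multiple of $\Z_p$ does. To our knowledge, the factors obtained so far for general log-concave measures are powers of $d$, see \cite{ln}. Throughout this section we write $\ell:=\log(ed)$.

\begin{theo}
\label{theo:sets}
For every Borel set $B$ with $\mu(B)\geq1/2$ and every $p\geq1$,
$$
\mu\left(B+C\ell\,\Z_p\right)\geq1-e^{-p}.
$$
\end{theo}

Given a norm, $\Z_p$ is contained in $\sigma_p$ times its unit ball. So if $F$ is $1$-Lipschitz for this norm, convex or not, and $m$ is a median of $F(X)$, then $\P(|F(X)-m|>C\ell\sigma_q)\leq2e^{-q}$ for all $q\geq1$. Integrating, and using $\sigma_q\leq C(q/p)\sigma_p$ for $q\geq p$, we get
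$$
\left(\E\,|F(X)-m|^p\right)^{1/p}\leq C\log(ed)\,\sigma_p .
$$

The proof of Theorem \ref{theo:sets} uses the following three results, the first and the third being recent preprints. Recall that isotropic means centered with identity covariance.
\begin{itemize}
\item[(A)] (Letwin \cite{letwin}, see also \cite{bkl}.) If $X$ is isotropic and log-concave, then $\Vert\E\,[(u\cdot X)\,X\otimes X]\Vert_{HS}^2\leq8|u|^2$ for every vector $u$.
\item[(B)] (The slicing theorem of Klartag and Lehec \cite{kl}.) A log-concave density on $\R^k$ with covariance matrix $\Gamma$ is bounded by $C^k(\det\Gamma)^{-1/2}$. Hence its differential entropy is at least $\frac12\log\det\Gamma-Ck$.
\item[(C)] (OpenAI \cite{openai}.) Let $\rho$ be a log-concave probability measure with a density and with barycenter $z$. Assume that $\int e^{(u\cdot(x-z))^2/a^2}d\rho(x)\leq2$ for all unit vectors $u$. Then $\rho$ satisfies a log-Sobolev inequality with constant $Ca^2$. By the Otto-Villani theorem \cite{bgl}, it follows that $W_2^2(\nu,\rho)\leq Ca^2H(\nu|\rho)$ for all $\nu$.
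\end{itemize}

Here is the strategy. Given a set $A$ of measure $e^{-p}$, we cut away the heavy tails of $\mu$ so as to obtain a convex set on which $\mu$ is subgaussian and which still contains a fair part of $A$. The cuts are made in a Euclidean structure adapted to $A$, which differs from the original one in few directions. Then (C) provides a short displacement from $B$ to $A$. Finally we observe this displacement through a Gaussian channel to show that it lies in a multiple of $\Z_p$.

We begin with a comparison with the standard Gaussian vector $G$. The upper bound is the theorem of Eldan and Lehec \cite{el} combined with (A), and the lower bound follows the method of Bizeul and Klartag \cite{bk}. We include the argument for convenience.

\begin{lemme}
\label{lem:gauss}
If $X$ is isotropic and log-concave in $\R^d$ and $F$ is a seminorm, then
$$
c\,\ell^{-1/2}\,\E F(G)\leq\E F(X)\leq C\,\ell^{1/2}\,\E F(G).
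$$
\end{lemme}

\begin{proof}
Eldan's stochastic localization \cite{eldan} is a martingale $(\mu_s)_{s\geq0}$ of probability measures, started at the law of $X$, such that $\mu_s$ has a log-concave density with respect to the centered Gaussian measure of covariance $I/s$. Its barycenter $a_s$ and covariance $A_s$ satisfy
$$
da_s=A_s\,dB_s,\qquad dA_s=\sum_iH_{i,s}\,dB_s^i-A_s^2\,ds,
$$
where $(B_s)$ is a Brownian motion and $H_{i,s}:=\int(x-a_s)_i\,(x-a_s)^{\otimes2}\,d\mu_s(x)$. By (A), we have $\sum_iH_{i,s}^2\leq8\Vert A_s\Vert_{\rm op}^3\,I$.

Let $\tau$ be the exit time of the spectrum of $A_s$ from $(1/2,2)$, and let $s_0\leq1/16$. On the event $\Omega:=\{\tau\leq s_0\}$, the martingale part of $A_\tau-I$ has operator norm at least $1/4$. The exponential inequality for matrix martingales \cite{bgm} gives $\P(\Omega)\leq2d\,e^{-c/s_0}$. Given a small universal $\eta>0$, we may thus take $s_0$ of order $1/\ell$ with $\P(\Omega)\leq\eta$.

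Put $M_s:=A_s$ for $s<\tau$ and $M_s:=I$ afterwards. Then $\xi:=\int_0^{s_0}M_s\,dB_s$ equals $a_{s_0}$ outside $\Omega$. Let $\varphi$ be $F$ or $F^2$. The function $(s,x)\mapsto\E\varphi(x+\kappa\sqrt{s_0-s}\,G)$ is convex in $x$. By It\^o's formula, along the martingale $\int_0^\cdot M_s\,dB_s$ it is a submartingale for $\kappa=1/2$ and a supermartingale for $\kappa=2$. Hence
$$
\E\varphi(\sqrt{s_0}\,G/2)\leq\E\varphi(\xi)\leq\E\varphi(2\sqrt{s_0}\,G).
$$
Moreover $\E\varphi(a_{s_0})\leq\E\varphi(X)$ by Jensen's inequality, and $\E F(X)^2\leq C(\E F(X))^2$ by Borell's lemma, the same being true for $G$. Splitting according to $\Omega$, we get
$$
\tfrac12\sqrt{s_0}\;\E F(G)\leq\E F(\xi)\leq\E F(X)+C\sqrt{\eta s_0}\;\E F(G).
$$
Harg\'e's inequality \cite{harge} gives $\int F(x-a_{s_0})\,d\mu_{s_0}(x)\leq s_0^{-1/2}\,\E F(G)$, so that in the same way
$$
\E F(X)\leq\E F(a_{s_0})+s_0^{-1/2}\,\E F(G)\leq\big(2\sqrt{s_0}+s_0^{-1/2}\big)\E F(G)+C\sqrt\eta\;\E F(X).
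$$
Both bounds follow when $\eta$ is small enough.
\end{proof}

The next lemma is the main step. It shows that the heavy tails can be removed by few convex cuts. The separation property used to count them is that of the convexified packings of \cite{amst}.

\begin{lemme}
\label{lem:cuts}
Let $\rho_1,\rho_2$ be log-concave probability measures with densities on $\R^d$, such that $\int x\otimes x\,d\rho_i\leq I$. Let $L:=C\sqrt\ell$, with $C$ large enough. There are a closed convex set $P$ and a countable family of convex sets $K_n$ covering its complement, such that for $i=1,2$,
\begin{equation}
\label{eq:cover}
\sum_n\rho_i(K_n)^{1/2}\leq\frac14 ,
\end{equation}
and for every unit vector $u$ and every integer $k\geq3$,
\begin{equation}
\label{eq:subgauss}
\rho_i\left(P\cap\{u\cdot x>2^kL\}\right)\leq e^{-4^k}.
\end{equation}
\end{lemme}

\begin{proof}
We construct a decreasing sequence of closed convex sets $P_k$, $k\geq3$, such that $P_k$ satisfies \eqref{eq:subgauss} at the level $k$. The set $P$ will be their intersection. By Chebyshev's inequality we can take $P_3=\R^d$.

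Let $k\geq4$, and write $r:=4^k$ and $s:=2^kL$. Start from $P'=P_{k-1}$. As long as there are an index $i$ and a unit vector $u$ such that the cap $D:=P'\cap\{u\cdot x>s\}$ has $\rho_i(D)>e^{-r}$, remove from $P'$ the larger convex set
$$
K:=P'\cap\{u\cdot x>s/2\}.
$$
We call this a cut of type $i$. Since $P'\subset P_{k-1}$, the set $K$ has measure at most $e^{-r/4}$ for both $\rho_1$ and $\rho_2$.

We claim that there are fewer than $N:=\lceil2e^{r/16}\rceil$ cuts of each type. Suppose not, and let $u_1,\ldots,u_N$ and $D_1,\ldots,D_N$ be the directions and the caps of the first $N$ cuts of type $i$, in chronological order. Then
\begin{equation}
\label{eq:separated}
u_j\cdot x>s\ \mbox{ on }D_j,\qquad u_j\cdot x\leq s/2\ \mbox{ on }D_{j'}\mbox{ for }j'>j .
\end{equation}
The measure $\rho_i$ is the image of an isotropic one by a map $x\mapsto z+Mx$ with $|z|\leq1$ and $\Vert M\Vert_{\rm op}\leq1$. So Lemma \ref{lem:gauss} gives
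$$
m:=2\int\max_{j\leq N}|u_j\cdot x|\,d\rho_i(x)\leq2+C\sqrt{\ell\log(2N)}\leq\frac{s}{64},
$$
by the choice of $L$. The convex set $S:=\{x:\max_j|u_j\cdot x|\leq m\}$ has $\rho_i(S)\geq1/2$. Consider the convex sets
$$
E_j:=\tfrac1{16}D_j+\tfrac{15}{16}S,\qquad j\leq N .
$$
By \eqref{eq:separated}, we have $u_j\cdot x>s/16-m$ on $E_j$, and $u_j\cdot x\leq s/32+m$ on $E_{j'}$ for $j'>j$. Hence these sets are pairwise disjoint. By log-concavity, each of them has measure
$$
\rho_i(E_j)\geq\rho_i(D_j)^{1/16}\rho_i(S)^{15/16}>\tfrac12\,e^{-r/16}\geq\frac1N ,
$$
which is absurd. The claim is proved.

The procedure therefore stops, and we let $P_k$ be the final set $P'$. The sets removed at this stage contribute at most $2Ne^{-r/8}\leq6e^{-r/16}$ to the sum in \eqref{eq:cover}. Summing over $k\geq4$ completes the proof.
\end{proof}

The last preliminary result says that conditioning on a convex set creates few directions of large variance. We write $\mu_Q$ for $\mu$ conditioned on a set $Q$.

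\begin{lemme}
\label{lem:det}
Let $\mu$ be isotropic and let $Q$ be a convex set with $\mu(Q)\geq e^{-r}$. There is a symmetric matrix $\Sigma\geq I$ such that
$$
\int x\otimes x\,d\mu_Q\leq C_0\,\Sigma\qquad\mbox{and}\qquad\log\det\Sigma\leq3r+1,
$$
where $C_0\geq1$ is universal.
\end{lemme}

\begin{proof}
Let $\gamma_1,\ldots,\gamma_k$ be the eigenvalues of the covariance matrix of $\mu_Q$ that exceed $C_0$, and let $E$ be the span of the corresponding eigenvectors. Denote by $f$ and $g$ the densities of the marginals of $\mu$ and $\mu_Q$ on $E$, and let $\mathsf h:=-\int g\log g$. Since $g\leq e^rf$, and since $\int g\log(\sqrt f/g)\leq\log\int\sqrt f$ by Jensen's inequality,
$$
r\geq\int g\log\frac gf=\mathsf h-2\int g\log\frac{\sqrt f}{g}\geq\mathsf h-2\log\int\sqrt f .
$$
Log-concavity gives $f(x/2)\geq\sqrt{f(0)f(x)}$, whence $\int\sqrt f\leq2^kf(0)^{-1/2}$. As $f$ is isotropic and log-concave, we also have $\log f(0)\geq\int f\log f\geq-\frac k2\log(2\pi e)$. Together with (B) applied to $g$, this yields
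$$
r\geq\frac12\sum_{i\leq k}\log\gamma_i-Ck ,
$$
with $C$ independent of $C_0$. Choosing $C_0:=e^{2C}$, we get $\sum_{i\leq k}\log(\gamma_i/C_0)\leq2r$.

Let $\Sigma_0$ be obtained from the covariance matrix of $\mu_Q$ by replacing each eigenvalue $\gamma$ with $\max(1,\gamma/C_0)$. The barycenter $z$ of $\mu_Q$ satisfies $|z|^2\leq e^r$ by Jensen's inequality. The matrix $\Sigma:=\Sigma_0+z\otimes z$ then has the required properties, because $\det\Sigma\leq(1+|z|^2)\det\Sigma_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:sets}]
The statement is invariant under linear maps, so we assume that $\mu$ is isotropic. Let $\Vert\cdot\Vert$ be the norm with unit ball $\Z_p$, that is,
$$
\Vert x\Vert=\sup_{t\in T}t\cdot x,\qquad T:=\{t:\Vert t\cdot X\Vert_p\leq1\}.
$$
It is enough to show that every measurable set $A$ with $\mu(A)\geq e^{-p}$ contains a point at distance at most $C\ell$ from $B$ for this norm.

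\emph{Step 1: choice of a convex cell.} We use a maximization borrowed from the work on sunflowers \cite{alwz}. Let $\omega$ be the supremum of $\mu(A\cap Q)/\mu(Q)^{1/2}$ over convex sets $Q$ of positive measure, so that $e^{-p}\leq\omega\leq1$. Fix $Q$ for which this ratio is at least $\omega/2$. Then $\mu(Q)^{1/2}\geq\omega/2$, and therefore
$$
\mu(Q)\geq\mu(A\cap Q)\geq e^{-2p}/4\geq e^{-4p}.
$$
Moreover for every convex set $K$,
\begin{equation}
\label{eq:spread}
\mu_{A\cap Q}(K)\leq\frac{\omega\,\mu(Q\cap K)^{1/2}}{(\omega/2)\,\mu(Q)^{1/2}}=2\,\mu_Q(K)^{1/2}.
\end{equation}

\emph{Step 2: a Euclidean coupling.} Let $\Sigma$ be given by Lemma \ref{lem:det} for $Q$, so that $\log\det\Sigma\leq13p$. Apply Lemma \ref{lem:cuts} to the images of $\mu$ and $\mu_Q$ by $(C_0\Sigma)^{-1/2}$, and pull the sets $P$ and $K_n$ back by this map, keeping their names. By \eqref{eq:cover} and \eqref{eq:spread}, we have $\mu(P)\geq15/16$ and $\mu_{A\cap Q}(P)\geq1/2$. Hence
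$$
\mu(A\cap P)\geq e^{-5p},\qquad\mu(B\cap P)\geq7/16 .
$$
By \eqref{eq:subgauss}, the image of $\mu_P$ by $(C_0\Sigma)^{-1/2}$ satisfies the assumption of (C) with $a=CL$. So by the triangle inequality for $W_2$, there is a coupling of $Y_1\sim\mu_{A\cap P}$ and $Y_2\sim\mu_{B\cap P}$ such that $D:=Y_1-Y_2$ satisfies
$$
\E\,[D\cdot\Sigma^{-1}D]\leq CL^2p .
$$
We shall prove that $\E\Vert D\Vert\leq C\ell$, which is enough.

\emph{Step 3: the observable part of $D$.} Let $U:=D+LG$, with $G$ independent of $(Y_1,Y_2)$, and let $M:=L^{-2}\,\E\,[D\otimes D]$. Since $\Sigma\geq I$,
$$
\log\det(I+M)\leq\log\det(\Sigma+M)\leq\log\det\Sigma+\tr(\Sigma^{-1}M)\leq Cp .
$$
The mutual information between $(Y_1,Y_2)$ and $U$ is at most $\frac12\log\det(I+M)$, because Gaussian laws maximize entropy at given second moments. By the chain rule, the conditional law $\nu_{i,U}$ of $Y_i$ given $U$ therefore satisfies $\E\,H(\nu_{i,U}|\mu)\leq Cp$ for $i=1,2$. Now \eqref{eq:entropy} and \eqref{eq:laplace} show that the barycenter of any measure $\nu$ has norm at most $C_1(1+H(\nu|\mu)/p)$. It follows that
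$$
\E\,\big\Vert\E[D\,|\,U]\big\Vert\leq C .
$$

\emph{Step 4: the remainder.} Set $R:=D-\E[D|U]=-L\,(G-\E[G|U])$. Comparing $\E[D|U]$ with the linear estimator $M(I+M)^{-1}U$, we get
$$
\E|R|^2\leq L^2\tr\big(M(I+M)^{-1}\big)\leq L^2\log\det(I+M)\leq CL^2p .
$$
For any subset $T_0$ of $T$ with at most $\lceil e^p\rceil$ points, Lemma \ref{lem:gauss} gives
$$
\E\max_{t\in T_0}|t\cdot G|\leq C\sqrt\ell\;\E\max_{t\in T_0}|t\cdot X|\leq C\sqrt\ell\;\lceil e^p\rceil^{1/p}\leq C\sqrt\ell .
$$
By Sudakov's minoration for Gaussian processes, $T$ cannot contain $\lceil e^p\rceil$ points at mutual Euclidean distances greater than $\gamma:=C\sqrt{\ell/p}$, for a large enough $C$. Take for $T_0$ a maximal subset with such mutual distances. It is a $\gamma$-net of $T$, and the previous display applies to it. Thus, by Jensen's inequality,
$$
\E\Vert R\Vert\leq\E\max_{t\in T_0}|t\cdot R|+\gamma\,\E|R|\leq2L\,\E\max_{t\in T_0}|t\cdot G|+C\gamma L\sqrt p\leq CL\sqrt\ell .
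$$
Since $L=C\sqrt\ell$, Steps 3 and 4 give $\E\Vert D\Vert\leq C\ell$.
\end{proof}

\section{Examples}
\label{sect:ex}

Let us first look at the Euclidean norm, for an isotropic log-concave vector. Here $\E|X|\leq\sqrt d$ and $\sigma_1\leq1$, so \eqref{eq:exp} with $p=1$ gives
$$
\P\left(|X|\geq(1+2\delta)\sqrt d\right)\leq C\,e^{-c\,\delta^2\sqrt d},\qquad\delta\in(0,1].
$$
This bound is known and is weaker than what the KLS theorem provides. It shows nevertheless that Sections \ref{sect:resampling} and \ref{sect:moments} contain a short proof of Paouris' inequality, together with a non-trivial upper tail estimate in the thin shell regime.

The situation is different for the maximum norm. Assume that the coordinates of a log-concave vector have tails of exponential power type, $\P(|X_i|>s)\leq2e^{-s^\alpha}$ for some $\alpha\geq1$, with no assumption on their dependence. The extreme points of the dual ball are the signed coordinate vectors, so $\sigma_p=\max_i\Vert X_i\Vert_p\leq Cp^{1/\alpha}$. Theorem \ref{theo:moments} with $p=s^\alpha$ yields
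$$
\P\Big(\max_i|X_i|\geq C\big(\E\max_i|X_i|+s\big)\Big)\leq e^{-s^\alpha},\qquad s\geq1 .
$$
A union bound would lose a factor $d$. For $\alpha>2$, such a decay is faster than what Poincar\'e or log-Sobolev inequalities can give.

We end with potentials that are not convex but whose Hessian is bounded from below, which is the setting of \cite{abj}. Lemma \ref{lem:resampling} is still available, and the defect in \eqref{eq:mccann} can be absorbed by a transport inequality.

\begin{prop}
\label{prop:semiconvex}
Let $\mu$ be a centered probability measure with a smooth potential $V$ such that $\nabla\nabla V\geq-K\,I$, where $K\geq0$. Assume that $W_2^2(\nu,\mu)\leq2\tau H(\nu|\mu)$ for all $\nu$. Then for $X\sim\mu$, every norm and every $\lambda>0$,
$$
\log\E\,e^{\lambda\Vert X\Vert}\leq(6+14K\tau)\,\lambda\,\E\Vert X\Vert+\frac12\sup_{\Vert t\Vert_*\leq1}\Lambda(2\lambda t).
$$
\end{prop}

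\begin{proof}
As in the proof of Theorem \ref{theo:ic}, it suffices to bound $\lambda\Psi_\nu(\infty)-h$ by the right-hand side, when the $t_j$ lie in the dual unit ball, $\nu$ has a bounded density with respect to $\mu$, and $h>H(\nu|\mu)$.

Inequality \eqref{eq:mccann} now holds with the additional term $\frac K2\ve(1-\ve)W_2^2(\nu_0,\nu_1)$. This term is at most $2K\tau\ve\,(H(\nu_0|\mu)+H(\nu_1|\mu))$. Let $r\geq2h$ and $\ve:=1/(6+14K\tau)$. Repeat the construction of Theorem \ref{theo:profile} with $I(J;X)\leq r/4$ and $I(J;Y)\leq r$. We find
$$
I(J;Z)\leq\frac r4+\frac32\,\ve r+\frac72\,K\tau\ve r=\frac r2 ,
$$
and Lemma \ref{lem:resampling} gives
$$
\Psi_\nu(r)-\Psi_\nu(r/2)\leq\ve^{-1}\left[\Psi_\mu(r/2)-\Psi_\mu(r/4)\right].
$$
Summing over $r=2^kh$, $k\geq1$, we obtain $\Psi_\nu(\infty)\leq\Psi_\nu(h)+\ve^{-1}\Psi_\mu(\infty)$. Finally $\Psi_\mu(\infty)\leq\E\Vert X\Vert$, while $\lambda\Psi_\nu(h)\leq h+\frac12\max_j\Lambda(2\lambda t_j)$ by \eqref{eq:entropy} and \eqref{eq:chain}.
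\end{proof}

For instance, consider on a finite graph of maximal degree $\Delta$ the potential
$$
V(x):=\sum_i\frac{x_i^4}{4}-\beta\sum_{i\sim j}x_ix_j ,\qquad\beta>0,
$$
whose two-site version is the last example of \cite{abj}. One can take $K=\beta\Delta$. When $\beta\Delta$ is small, a log-Sobolev inequality holds uniformly in the graph \cite{ledoux}, so that $\tau$ is bounded. For the maximum norm, Proposition \ref{prop:semiconvex} then reads
$$
\log\E\exp\Big(\lambda\max_i|X_i|\Big)\leq C\lambda\,\E\max_i|X_i|+\frac12\max_i\log\E\,e^{2\lambda X_i}.
$$
The deviations of the largest spin are thus controlled by its mean and by the one-site marginals, uniformly in the size of the system.

\end{document}
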